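\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\To}{\longrightarrow}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{I\!H}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title[Cohomology of the perfect cone compactification]{Stable and unstable cohomology of the perfect cone compactification of $\mathcal A_g$}
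\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rational cohomology of the perfect cone compactification of $\mathcal A_g$ does not stabilise. In every fixed odd degree $k\geq 3$ its dimension is at least $\exp(\frac12 g^2\log g-O(g^2))$, and for $k=3$ the exponent has the correct order of magnitude. By contrast, its intersection cohomology stabilises in degrees $k<g$, vanishes in odd degrees in this range, and is given by an explicit formula. The unstable classes are supported at boundary points attached to perfect lattices whose minimal vectors satisfy a single quadratic relation.
\end{abstract}

\maketitle

\section{Introduction}

Grushevsky, Hulek and Tommasi \cite{GHT} proved that the cohomology of the perfect cone compactification of $\mathcal A_g$ is independent of $g$ in degrees close to the top. This paper answers the corresponding stability question in fixed degree, both for ordinary cohomology and for intersection cohomology.

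We begin with some background. Let $\mathcal A_g$ be the moduli space of complex principally polarised abelian varieties of dimension $g$. It has dimension
\[
N=\frac{g(g+1)}{2}\ .
\]
By a theorem of Borel \cite{Borel1}, its rational cohomology agrees in small degrees with the polynomial ring
\begin{equation}\label{Adef}
\mathsf A=\Q[\lambda_1,\lambda_3,\lambda_5,\ldots]\ ,\qquad \deg\lambda_i=2i\ ,
\end{equation}
on the odd Chern classes of the Hodge bundle. Charney and Lee \cite{CharneyLee} showed that the cohomology of the Satake compactification also stabilises, even though that space is very singular.

The problem of stability for toroidal compactifications is discussed in \cite{Grushevsky, GHT, HulekTommasi}. The natural candidate is the perfect cone compactification
\[
X_g=\mathcal A_g^{\mathrm{Perf}}\ ,
\]
whose boundary is an irreducible divisor \cite{ShepherdBarron}. Taking the product with a fixed elliptic curve extends to a map
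\begin{equation}\label{fdef}
f: X_g\To X_{g+1}\ .
\end{equation}
The main theorem of \cite{GHT} states that $H^{2N-k}(X_g;\Q)$ is independent of $g$ for $g>k$ and is spanned by algebraic classes. In particular it vanishes for odd $k<g$. Since $X_g$ does not satisfy Poincar\'e duality, this determines neither $H^k(X_g;\Q)$ nor $\IH^k(X_g;\Q)$. To our knowledge, the stability of both has remained open.

\subsection{Instability of ordinary cohomology}
The first answer is negative.

\begin{thm}\label{thm: unstable}
There is an absolute constant $C$ such that, for every odd $k\geq3$ and all $g$ sufficiently large in terms of $k$,
\begin{equation}\label{lower}
\dim H^k(X_g;\Q)\ \geq\ \exp\left(\tfrac12\, g^2\log g-Cg^2\right)\ .
\end{equation}
Furthermore, $\dim H^3(X_g;\Q)\leq \exp(Cg^2\log g)$ for all $g\geq 4$.
\end{thm}

The groups $H^k(X_g;\Q)$ are stable for $k\leq 2$ (proposition \ref{prop: lowdegree}), so $3$ is the first degree in which stability fails. The failure is not visible on strata of bounded codimension: the classes we construct are supported at strata of dimension zero.

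The construction starts from the identity
\begin{equation}\label{intro: relation}
v\otimes v+\sum_{i<j}v_iv_j\,(e_i-e_j)\otimes(e_i-e_j)=0\ ,
\end{equation}
valid for any $v\in\R^{g+1}$ whose coordinates sum to zero. It expresses $v\otimes v$ as the Laplacian matrix of a complete graph with edge weights $-v_iv_j$. We find many lattices whose minimal vectors are exactly the roots $e_i-e_j$ and one further pair $\pm v$, where no coordinate of $v$ vanishes. The relation \eqref{intro: relation} then involves every minimal vector. It follows that such a lattice defines an isolated point of the locus where $X_g$ fails to be a rational homology manifold. Each such point contributes a class in odd degree, and the relations between these classes are bounded by the intersection cohomology of $X_g$.

\subsection{Stability of intersection cohomology}
The second answer is positive. Let $\mathcal C$ denote the set of equivalence classes of perfect cones of all ranks, including the zero cone (see \S\ref{sect: cones}). To each $\sigma\in\mathcal C$ are attached:
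\begin{enumerate}
\item a finite group $G_\sigma$ of automorphisms,
\item the ring $R_\sigma$ of polynomial functions on the rational span of $\sigma$, with linear functions placed in degree $2$,
\item the costalk $J_\sigma$ of the intersection complex of the affine toric variety of $\sigma$ at its fixed point.
\end{enumerate}
The last of these is a finite-dimensional, evenly graded representation of $G_\sigma$. If $\sigma$ is simplicial, it is a copy of $\Q$ in degree $2\dim\sigma$.

\begin{thm}\label{thm: stable}
For $k<g$, the group $\IH^k(X_g;\Q)$ is isomorphic to the part of degree $k$ of
\begin{equation}\label{stableformula}
\mathsf A\otimes\bigoplus_{\sigma\in\mathcal C}\left(R_\sigma\otimes J_\sigma\right)^{G_\sigma}\ .
\end{equation}
This is finite-dimensional, independent of $g$, and zero if $k$ is odd. In the same range, the map \eqref{fdef} induces an isomorphism $\IH^k(X_{g+1};\Q)\cong \IH^k(X_g;\Q)$.
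\end{thm}

\subsection{Earlier work and further questions}
The proof of theorem \ref{thm: stable} follows the strategy of \cite{GHT}: one computes the stable cohomology of each stratum and assembles the results by a parity argument. Proposition \ref{prop: stratum} is essentially their computation, which we reprove in order to allow coefficients. The additional input is that the costalks $J_\sigma$ are even and lie in sufficiently high degrees.

The way in which isolated singularities create odd cohomology is familiar from the theory of the defect of nodal threefolds \cite{NamikawaSteenbrink}. Enlarging the root lattice $A_g$ to obtain new perfect lattices goes back to Coxeter \cite{Coxeter}, and our count of overlattices is the averaging argument behind the Minkowski--Hlawka theorem \cite{Rogers}. The count also gives a lower bound for the number of perfect lattices which exceeds that of Bacher \cite{Bacher}; we make no claim of priority for this by-product.

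We do not determine whether the Betti numbers of $X_g$ in a fixed \emph{even} degree $k\geq4$ are bounded. It would also be interesting to describe the inverse limit of the groups $H^k(X_g;\Q)$, since the classes constructed here restrict to zero on $X_{g-1}$.

\subsection{Contents}
In \S\ref{sect: notations} we state the results we need on toric varieties and symplectic groups, and \S\ref{sect: strata} describes the stratification of $X_g$. Theorem \ref{thm: stable} is proved in \S\ref{sect: IH}. The lattices are constructed and counted in \S\ref{sect: lattices}, which is elementary and independent of \S\ref{sect: IH}. Theorem \ref{thm: unstable} is deduced in \S\ref{sect: odd}, and \S\ref{sect: examples} gives examples.

\section{Notations and conventions}\label{sect: notations}

All cohomology has rational coefficients. We regard $X_g$ as a complex analytic Deligne--Mumford stack. Its cohomology and intersection cohomology agree with those of its coarse moduli space, which is a projective variety.

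The intersection complex $\IC$ \cite{GM} is normalised so that on the smooth locus it is the constant sheaf $\Q$ in degree $0$. Cohomology sheaves are denoted by $\HH^j$. We write $\Sym^2W$ for the symmetric tensors in $W\otimes W$, and $w^2$ for $w\otimes w$.

\subsection{Reminders on toric varieties}\label{sect: toric}
Let $\sigma$ be a strictly convex rational polyhedral cone of dimension $d\geq1$, with rational span $\langle\sigma\rangle$. It defines an affine toric variety $Z_\sigma$ of dimension $d$ with a unique fixed point. Let $I_\sigma$ and $J_\sigma$ be the cohomology of the stalk and of the costalk of $\IC$ at that point. We use the following facts \cite{Stanley, Fieseler, DenefLoeser}.
\begin{enumerate}
\item[(T1)] One has $I^0_\sigma=\Q$, and $I^j_\sigma=0$ if $j$ is odd or $j\geq d$. The dimension of $I^2_\sigma$ is the number of extremal rays of $\sigma$ minus $d$.
\item[(T2)] By Verdier duality, $J_\sigma^j$ is dual to $I_\sigma^{2d-j}$. Hence $J^j_\sigma=0$ unless $j$ is even and $j\geq d+1$.
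\item[(T3)] On the toric variety of a simplicial fan, $\IC=\Q$.
\end{enumerate}
For the zero cone we set $I_\sigma=J_\sigma=\Q$, in degree $0$.

\subsection{Reminders on symplectic groups}
The following theorem is due to Borel \cite{Borel1, Borel2}. For the stated range, see \cite{Tshishiku}.

\begin{thm}\label{thm: Borel}
Let $V$ be a finite-dimensional algebraic representation of $\Sp_{2h}$ over $\Q$. For $p<h$, the natural map
\[
\mathsf A^p\otimes V^{\Sp_{2h}}\To H^p(\Sp_{2h}(\Z);V)
\]
is an isomorphism.
\end{thm}

\section{Perfect cones and boundary strata}\label{sect: strata}

\subsection{Perfect cones}\label{sect: cones}
Let $L$ be a lattice in a Euclidean space $E$ of dimension $g$. Its \emph{minimal vectors} are its shortest non-zero vectors. They are primitive, and there are at most $2^g-1$ of them up to sign. The \emph{perfect cone} of $L$ is
\[
\sigma(L)=\sum_{w\text{ minimal}}\R_{\geq0}\,w^2\ \subset\ \Sym^2E\ .
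\]
Its extremal rays are exactly those spanned by the $w^2$. The lattice is called \emph{perfect} if $\sigma(L)$ has the maximal dimension $N$.

A choice of basis of $L$ identifies $\sigma(L)$ with a cone in $\Sym^2\R^g$. Voronoi showed that the cones obtained in this way, together with $\{0\}$, form a fan $\Sigma_g$ with finitely many $\GL_g(\Z)$-orbits, in which every cone is a face of a cone of dimension $N$. The orbits of cones of dimension $N$ correspond to perfect lattices up to similarity. See \cite{Martinet, AMRT}.

The \emph{rank} of a cone is the dimension of the space spanned by the vectors $w$ whose squares generate it. Clearly
\begin{equation}\label{rankdim}
\mathrm{rank}\,\sigma\leq\dim\sigma\ .
\end{equation}
The cones of $\Sigma_g$ which lie in $\Sym^2\R^r$ are exactly those of $\Sigma_r$. Consequently, $\GL_g(\Z)$-orbits of cones of rank $r$ in $\Sigma_g$ are in bijection with $\GL_r(\Z)$-orbits of cones of rank $r$ in $\Sigma_r$.

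\begin{defn}
Let $\mathcal C$ be a set of representatives for the $\GL_r(\Z)$-orbits of cones of rank $r$ in $\Sigma_r$, for all $r\geq0$. For $\sigma\in\mathcal C$ of rank $r$, let $G_\sigma\subset\GL_r(\Z)$ be its stabiliser, which is finite.
\end{defn}

By \eqref{rankdim}, the set $\mathcal C$ contains only finitely many cones of each dimension.

\subsection{Local structure of the compactification}\label{sect: charts}
We recall the standard description of $X_g$ along its boundary \cite{AMRT}, \cite[Chapter IV]{FaltingsChai}. There is one stratum $S_\sigma$ for each $\sigma\in\mathcal C$ of rank $r\leq g$. It is smooth, connected, and of codimension $\dim\sigma$. Its closure consists of the strata of those cones which have a face equivalent to $\sigma$.

Put $h=g-r$, $H=\Q^{2h}$ and $W=\Q^r$, and let $\omega$ be the symplectic form on $H$. The stabiliser in $\Sp_{2g}$ of the standard isotropic subspace $W$ has Levi subgroup $\Sp_{2h}\times\GL_r$. Its unipotent radical $U$ has Lie algebra
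\[
\mathfrak u=(H\otimes W)\oplus\Sym^2W\ ,
\]
in which $\Sym^2W$ is central and
\begin{equation}\label{bracket}
[x\otimes w,\,x'\otimes w']=\omega(x,x')\,(w\otimes w'+w'\otimes w)\ .
\end{equation}
Let $P_\sigma=(\Sp_{2h}(\Z)\times G_\sigma)\ltimes U(\Z)$. Let $T_\sigma$ be the affine toric variety of $\sigma$ with respect to the lattice $\Sym^2\Z^r$, and $O_\sigma$ its closed orbit, so that $T_\sigma\cong Z_\sigma\times O_\sigma$. Finally, let
\[
B=\mathfrak H_h\times\C^{hr}\ ,
\]
where $\mathfrak H_h$ is the Siegel upper half-space.

The group $P_\sigma/\Sym^2\Z^r$ acts on $T_\sigma\times B$, compatibly with an action on $B$. On the fibres $T_\sigma$, an element acts by its image in $G_\sigma$, composed with a translation by the torus. The quotient of a neighbourhood of $O_\sigma\times B$ maps to $X_g$ by a local isomorphism, which identifies the quotient of $O_\sigma\times B$ with $S_\sigma$.

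\begin{lem}\label{lem: localsystem}
Let $i_\sigma$ denote the inclusion of $S_\sigma$.

(i). The stratum $S_\sigma$ is the quotient of a contractible manifold by the group
\[
(\Sp_{2h}(\Z)\times G_\sigma)\ltimes U_\sigma\ ,\qquad\text{where}\quad U_\sigma=U(\Z)/(\Sym^2\Z^r\cap\langle\sigma\rangle)\ .
\]

(ii). The sheaf $\HH^j(i_\sigma^!\,\IC)$ is the local system attached to the representation $J^j_\sigma$, on which this group acts through its quotient $G_\sigma$.
\end{lem}

\begin{proof}
For (i), pass to the universal cover $(\Sym^2W/\langle\sigma\rangle)_{\C}\times B$ of $O_\sigma\times B$.

For (ii), the product decomposition of $T_\sigma\times B$ shows that the pull-back of the sheaf to $O_\sigma\times B$ is constant with fibre $J^j_\sigma$. Translations act trivially on this fibre because the torus is connected. The group $G_\sigma$ preserves the transverse slice $Z_\sigma\subset T_\sigma$, which is the closure of the subtorus defined by $\langle\sigma\rangle$, and therefore acts by its natural action on $J_\sigma^j$.
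\end{proof}

\begin{rem}\label{rem: f}
The map \eqref{fdef} sends each stratum $S_\sigma$ of $X_g$ to the stratum of $X_{g+1}$ with the same label (see \cite{GHT}). In the charts above, it is the product of the identity on $T_\sigma$ with an embedding of manifolds $\mathfrak H_h\times\C^{hr}\rightarrow\mathfrak H_{h+1}\times\C^{(h+1)r}$. It follows that $f^*\IC=\IC$, and that $f^*$ commutes with the functors $i_\sigma^!$ when applied to $\IC$. In particular, $f$ induces a map on intersection cohomology.
\end{rem}

\section{Stable intersection cohomology}\label{sect: IH}

\subsection{Cohomology of a stratum}

\begin{prop}\label{prop: stratum}
Let $\sigma\in\mathcal C$ have rank $r\leq g$, and let $V$ be a finite-dimensional representation of $G_\sigma$, viewed as a local system on $S_\sigma$. In degrees less than $h=g-r$,
\[
H^*(S_\sigma;V)\ \cong\ \mathsf A\otimes(R_\sigma\otimes V)^{G_\sigma}\ .
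\]
In these degrees, restriction along $f$ from the corresponding stratum of $X_{g+1}$ is an isomorphism.
\end{prop}

\begin{proof}
We may assume that $h\geq1$. Let $\Gamma=\Sp_{2h}(\Z)\ltimes U_\sigma$. Since $G_\sigma$ is finite, lemma \ref{lem: localsystem} (i) gives
\[
H^*(S_\sigma;V)=\left(H^*(\Gamma)\otimes V\right)^{G_\sigma}\ .
\]
It therefore suffices to compute $H^*(\Gamma)$ as a representation of $G_\sigma$.

The group $U_\sigma$ is a lattice in the unipotent group with Lie algebra $\mathfrak u/\langle\sigma\rangle$. By Nomizu's theorem \cite{Nomizu}, its cohomology is naturally isomorphic to that of this Lie algebra. It is computed by the complex
\begin{equation}\label{CE}
\textstyle\bigwedge(H\otimes W)^\vee\otimes\bigwedge\sigma^\perp\ ,
\end{equation}
where $\sigma^\perp\subset(\Sym^2W)^\vee$ is the annihilator of $\sigma$. By \eqref{bracket}, the differential vanishes on the first factor and sends $\ell\in\sigma^\perp$ to $\omega\otimes\ell\in\bigwedge^2(H\otimes W)^\vee$, up to a non-zero constant. This is a complex of algebraic representations of $\Sp_{2h}$, so taking invariants commutes with cohomology.

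The fundamental theorems of invariant theory \cite{Weyl} state that the $\Sp_{2h}$-invariants of $(H^\vee)^{\otimes m}$ are spanned by the products of copies of $\omega$ indexed by perfect matchings of $m$ points, and that these are linearly independent for $m\leq2h$. Hence $\ell\mapsto\omega\otimes\ell$ induces an isomorphism
\[
\Sym\left((\Sym^2W)^\vee\right)\To\left(\textstyle\bigwedge(H\otimes W)^\vee\right)^{\Sp_{2h}}
\]
in degrees at most $2h$, where the generators on the left have degree $2$. In this range, the invariant part of \eqref{CE} is the Koszul complex of the inclusion $\sigma^\perp\subset(\Sym^2W)^\vee$. The cohomology of that Koszul complex is the symmetric algebra on the quotient $\langle\sigma\rangle^\vee$, which is $R_\sigma$. Therefore
\[
H^q(U_\sigma)^{\Sp_{2h}}=R_\sigma^q\qquad\text{for }q<h\ .
\]

By theorem \ref{thm: Borel}, the Hochschild--Serre spectral sequence of $\Gamma$ satisfies
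\begin{equation}\label{E2}
E_2^{p,q}=H^p(\Sp_{2h}(\Z);H^q(U_\sigma))=\mathsf A^p\otimes R^q_\sigma\qquad\text{for }p,q<h\ .
\end{equation}
These groups vanish unless $p$ and $q$ are both even. A differential leaving a term of total degree less than $h$ is therefore zero, unless its target is a quotient of $E_2^{h,0}$. In that case it is also zero, since $\Gamma\rightarrow\Sp_{2h}(\Z)$ has a section. The spectral sequence is $G_\sigma$-equivariant, and $G_\sigma$ acts trivially on $\mathsf A$. This proves the first statement.

Restriction from genus $g+1$ to genus $g$ preserves the classes $\lambda_i$ and $\omega\otimes\ell$. It is thus an isomorphism on the terms \eqref{E2}, which proves the second statement.
\end{proof}

\begin{cor}\label{cor: support}
Let $\sigma\in\mathcal C$ be non-zero, of rank $r\leq g$. The group $H^k(S_\sigma;i_\sigma^!\,\IC)$ vanishes for odd $k\leq g$. For $k<g$, it is isomorphic to the part of degree $k$ of $\mathsf A\otimes(R_\sigma\otimes J_\sigma)^{G_\sigma}$.
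\end{cor}

\begin{proof}
By lemma \ref{lem: localsystem} (ii), there is a spectral sequence
\[
H^p(S_\sigma;J^j_\sigma)\ \Longrightarrow\ H^{p+j}(S_\sigma;i^!_\sigma\,\IC)\ .
\]
If $J^j_\sigma\neq0$, then $j$ is even and $j\geq\dim\sigma+1\geq r+1$, by (T2) and \eqref{rankdim}. If in addition $p+j\leq g$, then $p<g-r$ and proposition \ref{prop: stratum} applies. Thus all terms of odd total degree at most $g$ vanish. It follows that the terms of total degree less than $g$ meet no non-zero differential.
\end{proof}

\subsection{Proof of theorem \ref{thm: stable}}
Let $X_g^{(d)}$ be the union of the strata of codimension at most $d$. It is open in $X_g$, and $X_g^{(0)}=\mathcal A_g$. For $d\geq1$ there is a long exact sequence
\begin{equation}\label{LES}
\cdots\rightarrow\bigoplus_{\dim\sigma=d}H^k(S_\sigma;i_\sigma^!\,\IC)\rightarrow\IH^k(X_g^{(d)})\rightarrow\IH^k(X_g^{(d-1)})\rightarrow\cdots
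\end{equation}
By theorem \ref{thm: Borel}, one has $\IH^k(X_g^{(0)})=\mathsf A^k$ for $k<g$. Corollary \ref{cor: support} and induction on $d$ show that $\IH^k(X_g^{(d)})=0$ for all odd $k<g$.

If $k<g$ is even, then the three terms displayed in \eqref{LES} form a short exact sequence. Indeed, the preceding term vanishes by what we have just shown, and the following term vanishes by corollary \ref{cor: support}, since $k+1\leq g$ is odd. Hence $\IH^k(X_g)$ is isomorphic to the part of degree $k$ of the sum \eqref{stableformula}, taken over the cones of rank at most $g$.

By (T2), a non-zero cone contributes in degree $k$ only if $\dim\sigma<k$. There are finitely many such cones, and by \eqref{rankdim} they all have rank less than $g$. The restriction on the rank may therefore be dropped, which proves the formula.

Finally, by remark \ref{rem: f}, the map $f$ induces maps between the sequences \eqref{LES}, and between the spectral sequences of corollary \ref{cor: support}, for $X_{g+1}$ and $X_g$. The strata of rank $g+1$ do not contribute in degrees at most $g$. On all other terms of total degree less than $g$, these maps are isomorphisms by proposition \ref{prop: stratum}. The last assertion follows by induction on $d$. \qed

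\section{Perfect lattices with a single relation}\label{sect: lattices}

\begin{defn}\label{def: circuit}
A cone $\sigma\in\Sigma_g$ of dimension $N$ is a \emph{circuit cone} if:
\begin{enumerate}
\item it has exactly $N+1$ extremal rays,
\item every coefficient in the linear relation between their generators is non-zero,
\item the group $G_\sigma$ preserves the signs of these coefficients.
\end{enumerate}
Its \emph{width} is the smaller of the number of positive coefficients and the number of negative coefficients.
\end{defn}

The relation in (2) is unique up to a scalar, by (1). The aim of this section is to prove the following.

\begin{thm}\label{thm: count}
There is an absolute constant $C_0$ such that, for all sufficiently large $g$, the fan $\Sigma_g$ contains at least $\exp(\frac12g^2\log g-C_0g^2)$ inequivalent circuit cones of width at least $g$.
\end{thm}

\subsection{Adding one minimal vector to a root lattice}
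Put $n=g+1$. Let $E\subset\R^n$ be the hyperplane of vectors whose coordinates sum to zero, and let $A_g=E\cap\Z^n$. The minimal vectors of $A_g$ are the roots $e_i-e_j$, which have squared length $2$.

\begin{defn}
Let $q\geq 3$ be an integer and $a\in A_g$. The pair $(a,q)$ is \emph{admissible} if
\[
|a|^2=2q^2\ ,\qquad 0<|a_i|<q/2\quad\text{for all }i\ ,
\]
and more than $q^2/2$ of the coordinates $a_i$ are equal to $\pm1$.
\end{defn}

\begin{lem}\label{lem: exists}
For all sufficiently large $n$, there is an admissible pair with $q\leq\sqrt n$.
\end{lem}

\begin{proof}
Let $q$ be the least positive integer with $2q^2\geq n+14$. Then $2q^2-n=O(\sqrt n)$. Every integer greater than $13$ is a non-negative integer combination of $3$ and $8$, so
\[
2q^2-n=3s+8t
\]
for some integers $s,t\geq0$, both $O(\sqrt n)$. Let $u=n-s-t$. Since $n\equiv s\pmod2$, we have $u\equiv 2s+3t\pmod 2$. For large $n$,
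\[
u\geq2s+3t\ ,\qquad u>q^2/2\ ,\qquad 6<q\leq\sqrt n\ .
\]
Let $a$ have $s$ coordinates equal to $2$ and $t$ equal to $3$. Let $\frac12(u-2s-3t)$ of the remaining coordinates equal $1$, and the other $\frac12(u+2s+3t)$ equal $-1$. The coordinates sum to zero, and $|a|^2=u+4s+9t=2q^2$.
\end{proof}

Given an admissible pair $(a,q)$, set
\[
v=a/q\ ,\qquad L_0=A_g+\Z v\ ,\qquad \mathcal M=\{e_i-e_j:i\neq j\}\cup\{\pm v\}\ .
\]

\begin{lem}\label{lem: minimal}
The set of minimal vectors of $L_0$ is $\mathcal M$.
\end{lem}

\begin{proof}
All elements of $\mathcal M$ have squared length $2$. Consider a non-zero vector $w=mv+x$, where $m\in\Z$ and $x\in A_g$. Since $qv\in A_g$, we may change $m$ by any multiple of $q$.

If $m=0$, then $|w|^2\geq2$, with equality only for the roots. If $m=\pm1$ and $x\neq0$, then $|w|>|v|$, because all coordinates of $v$ lie in $(-\frac12,\frac12)$. If $m\not\equiv0,\pm1\pmod q$, then $|w_i|\geq2/q$ whenever $a_i=\pm1$, and hence
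\[
|w|^2>\frac{q^2}{2}\cdot\frac{4}{q^2}=2\ .\qedhere
\]
\end{proof}

\begin{lem}\label{lem: circuit}
(i). At most $2\cdot n!$ linear automorphisms of $E$ preserve $\mathcal M$.

(ii). Let $g\geq3$. If $L\subset E$ is any lattice whose set of minimal vectors is $\mathcal M$, then $\sigma(L)$ is a circuit cone of width at least $g$.
\end{lem}

\begin{proof}
The $N$ tensors $(e_i-e_j)^2$, for $i<j$, are linearly independent, as one sees from their off-diagonal entries. They therefore form a basis of $\Sym^2E$. We have
\begin{equation}\label{relation}
v^2+\sum_{i<j}v_iv_j\,(e_i-e_j)^2=0\ .
\end{equation}
Indeed, the off-diagonal entries cancel, and the $i$-th diagonal entry is $v_i\sum_jv_j=0$. Up to a scalar, \eqref{relation} is the only relation between the $N+1$ squares of elements of $\mathcal M$. Its coefficients other than the first satisfy $0<|v_iv_j|<1$.

A linear automorphism preserving $\mathcal M$ permutes these squares, and so multiplies \eqref{relation} by a scalar. Since $v^2$ is the unique term whose coefficient has maximal absolute value, the automorphism fixes $v^2$, and the scalar is $1$. Hence it preserves the signs of the coefficients. It also permutes the roots, and (i) follows because the root system $A_g$ has at most $2\cdot n!$ automorphisms.

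An element of the stabiliser of $\sigma(L)$ permutes the lines through the minimal vectors. These vectors are primitive, so it preserves $\mathcal M$. Thus $\sigma(L)$ is a circuit cone. If $v$ has $m$ positive coordinates, then $1\leq m\leq n-1$, and \eqref{relation} has $m(n-m)\geq g$ negative coefficients. The number of positive coefficients is at least
\[
N+1-\frac{n^2}{4}=\frac{n(n-2)}{4}+1\geq g\ .\qedhere
\]
\end{proof}

\subsection{Counting overlattices (proof of theorem \ref{thm: count})}
Let $g$ be large, and construct $L_0$ from the pair given by lemma \ref{lem: exists}. The covolume of $A_g$ is $\sqrt n$, so that of $L_0$ is at least $\sqrt n/q\geq1$. Any point of $E$ can be moved into $A_g$ by rounding each of its coordinates up or down. The covering radius of $L_0$ is therefore at most $\sqrt n$.

The unit ball in dimension $g$ has volume at most $(2\pi e/g)^{g/2}$. Hence the ball of radius $2$ has volume at most $1/K$, where
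\[
K=\left(\frac{g}{8\pi e}\right)^{g/2}\ .
\]
By Bertrand's postulate, there is a prime $p$ with $K/4\leq p\leq K/2$. As $g$ is large, $\sqrt2+\sqrt n/p\leq2$. The Voronoi cells of $p^{-1}L_0$ centred at points of length at most $\sqrt2$ are then contained in the ball of radius $2$. Each has volume at least $p^{-g}$, and so
\begin{equation}\label{shortcount}
\#\{x\in p^{-1}L_0\ :\ |x|^2\leq2\}\ \leq\ \frac{p^g}{K}\ \leq\ \frac{p^{g-1}}{2}\ .
\end{equation}

The lattices $L$ which contain $L_0$ with index $p$ correspond to the lines in the vector space $p^{-1}L_0/L_0\cong\mathbb F_p^g$. There are at least $p^{g-1}$ of them, and each element of $p^{-1}L_0\setminus L_0$ lies in exactly one. By \eqref{shortcount}, at least $p^{g-1}/2$ of these lattices contain no vector of squared length at most $2$ outside $L_0$. By lemma \ref{lem: minimal}, each such lattice has $\mathcal M$ as its set of minimal vectors. By lemma \ref{lem: circuit} (ii), it defines a circuit cone of width at least $g$.

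Suppose that two such lattices $L,L'$ define equivalent cones in $\Sigma_g$. Then there is an isomorphism of abelian groups $L\rightarrow L'$ which carries $\sigma(L)$ to $\sigma(L')$. It respects extremal rays and primitive vectors, so its linear extension to $E$ preserves $\mathcal M$. By lemma \ref{lem: circuit} (i), each equivalence class contains at most $2\cdot n!$ of our lattices. The number of classes is thus at least
\[
\frac{p^{g-1}}{4\cdot n!}=\exp\left(\tfrac12g^2\log g-O(g^2)\right)\ .
\]
This completes the proof. \qed

\section{Cohomology classes in odd degree}\label{sect: odd}

\subsection{The singularity of a circuit cone}
We compute the stalk $I_\sigma$ using one of the two standard triangulations of a circuit (compare \cite{Reid}).

\begin{lem}\label{lem: stalk}
Let $\sigma$ be a circuit cone of width $m$. All its proper faces are simplicial, and $I^{2j}_\sigma$ is the trivial one-dimensional representation of $G_\sigma$ for $0\leq j<m$.
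\end{lem}

\begin{proof}
Any proper subset of the generators is linearly independent, which proves the first statement. Write the relation between the generators $y_\rho$ as
\[
\sum_{\rho\in D}c_\rho y_\rho=\sum_{\rho\in D'}c_\rho y_\rho\ ,
\]
where all $c_\rho>0$, $|D|=m$, and $|D'|=N+1-m\geq m$. The common value of the two sides lies in the interior of $\sigma$.

Every point of $\sigma$ has a unique expression as a non-negative combination of the $y_\rho$ in which some coefficient indexed by $D$ is zero. Hence the subsets of $D\cup D'$ which do not contain $D$ generate a simplicial fan with support $\sigma$. This fan contains all proper faces of $\sigma$, and is invariant under $G_\sigma$ by definition \ref{def: circuit} (3). It defines a proper $G_\sigma$-equivariant morphism
\[
\pi:\widetilde Z\To Z_\sigma\ ,
\]
which is an isomorphism away from the fixed point.

A subset which omits some $\rho\in D$ and some $\rho'\in D'$ generates a cone in the boundary of $\sigma$. To see this, use the linear form with values $1/c_\rho$ on $y_\rho$, $1/c_{\rho'}$ on $y_{\rho'}$, and $0$ on the other generators. The cones of the fan which meet the interior of $\sigma$ are therefore exactly those whose generators include $D'$. It follows that the fibre $F$ of $\pi$ over the fixed point is the orbit closure attached to $D'$. It is a complete simplicial toric variety of dimension $m-1$ and Picard number one (or a point, if $m=1$). So it is projective, and has the rational cohomology ring of $\mathbb P^{m-1}$. The finite group $G_\sigma$ fixes an ample class, and thus acts trivially on $H^*(F)$.

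Since $2(m-1)<N$, the morphism $\pi$ is small. By (T3) it follows that $R\pi_*\Q=\IC$, and hence $I_\sigma=H^*(F)$ equivariantly.
\end{proof}

\subsection{Comparison with intersection cohomology}
Let $\KK$ be the cone of the canonical morphism $\Q\rightarrow\IC$ on $X_g$. It gives a long exact sequence
\begin{equation}\label{compare}
\cdots\rightarrow H^k(X_g)\rightarrow\IH^k(X_g)\rightarrow H^k(X_g;\KK)\rightarrow H^{k+1}(X_g)\rightarrow\cdots
\end{equation}
By \S\ref{sect: charts} and (T1), we have $\HH^j(\KK)=0$ for $j<2$, and $\HH^j(\KK)=\HH^j(\IC)$ for $j\geq2$.

\begin{prop}\label{prop: lower}
Let $j\geq1$, and let $c(g,j)$ be the number of equivalence classes of circuit cones in $\Sigma_g$ of width greater than $j$. Then $\dim H^{2j}(X_g;\KK)\geq c(g,j)$, and
\[
\dim H^{2j+1}(X_g)\ \geq\ c(g,j)-\dim\IH^{2j}(X_g)\ .
\]
\end{prop}

\begin{proof}
Let $\sigma$ be such a cone. Its stratum $S_\sigma$ is a point with stabiliser $G_\sigma$, near which $X_g$ is isomorphic to the quotient of $Z_\sigma$ by $G_\sigma$. The proper faces of $\sigma$ are simplicial, so by (T3) the complex $\KK$ is acyclic on a punctured neighbourhood of $S_\sigma$. Thus $S_\sigma$ is an isolated point of the support of $\KK$. It contributes a direct summand $(I^{2j}_\sigma)^{G_\sigma}$ to $H^{2j}(X_g;\KK)$, which is one-dimensional by lemma \ref{lem: stalk}. Inequivalent cones give distinct points, whence the first inequality. The second follows from \eqref{compare}.
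\end{proof}

\begin{prop}\label{prop: lowdegree}
Let $g\geq4$. The map $H^k(X_g)\rightarrow\IH^k(X_g)$ is an isomorphism for $k\leq2$, and
\begin{equation}\label{H3}
H^3(X_g)\ \cong\ H^2(X_g;\KK)\ \cong\ H^0(X_g;\HH^2(\IC))\ .
\end{equation}
The dimension of this group is at most $2^g$ times the number of similarity classes of perfect lattices of rank $g$.
\end{prop}

\begin{proof}
Since $H^k(X_g;\KK)=0$ for $k<2$, the map in question is bijective for $k\leq1$ and injective for $k=2$. By theorem \ref{thm: stable}, the group $\IH^3(X_g)$ vanishes and $\IH^2(X_g)$ has dimension $2$: the zero cone and the unique cone of dimension one each contribute one class.

The group $H^2(X_g)$ contains two independent classes, namely an ample class and the pull-back of an ample class on the Satake compactification. The latter is non-zero, but vanishes on curves contracted by the map to the Satake compactification. Therefore $H^2(X_g)\cong\IH^2(X_g)$. The first isomorphism in \eqref{H3} now follows from \eqref{compare}, and the second from the vanishing of $\HH^j(\KK)$ for $j<2$.

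The sheaf $\HH^2(\IC)$ is locally constant on each stratum. The strata are connected, and the closure of each contains a stratum of dimension zero. A global section is therefore determined by its germs at the strata of dimension zero. These strata correspond to perfect lattices. By (T1), each of the stalks has dimension at most the number of extremal rays of the cone, which is less than $2^g$.
\end{proof}

\subsection{Proof of theorem \ref{thm: unstable}}
Write $k=2j+1$ with $j\geq1$. For large $g$, theorem \ref{thm: count} gives
\[
c(g,j)\geq\exp\left(\tfrac12g^2\log g-C_0g^2\right)\ .
\]
By theorem \ref{thm: stable}, the dimension of $\IH^{2j}(X_g)$ is constant for $g>2j$. Proposition \ref{prop: lower} then implies \eqref{lower} for any fixed $C>C_0$ and all sufficiently large $g$.

A theorem of van Woerden \cite{vanWoerden} states that the number of similarity classes of perfect lattices of rank $g$ is at most $\exp(O(g^2\log g))$. The upper bound for $H^3(X_g)$ follows from proposition \ref{prop: lowdegree}, after increasing $C$ if necessary. \qed

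\section{Examples}\label{sect: examples}

\subsection{A circuit cone in genus $17$}
Take $n=18$ and $q=3$, and let $a$ have nine coordinates equal to $1$ and nine equal to $-1$. This pair is admissible. The lattice
\[
A_{17}+\Z\cdot\tfrac13(1,\ldots,1,-1,\ldots,-1)
\]
has $154$ pairs of minimal vectors, whereas $N=153$. The relation \eqref{relation} has $73$ positive and $81$ negative coefficients, so the associated circuit cone has width $73$. Propositions \ref{prop: lower} and \ref{prop: lowdegree} imply that
\[
H^3(X_{17})\neq0\ ,\qquad\text{although}\qquad\IH^3(X_{17})=0\ .
\]

\subsection{Stable intersection cohomology in low degrees}
All perfect cones of dimension at most $9$ are simplicial \cite{DHS}. Together with (T2), this shows that only cones of dimension at most $3$ contribute to \eqref{stableformula} in degrees at most $6$. Their contributions have the following dimensions.
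\[
\begin{array}{l|cccc}
\text{generators of }\sigma & k=0 & k=2 & k=4 & k=6\\ \hline
\text{none} & 1&1&1&2\\
e_1^2 & &1&2&3\\
e_1^2,\ e_2^2 & & &1&2\\
e_1^2,\ e_2^2,\ e_3^2 & & & &1\\
e_1^2,\ e_2^2,\ (e_1-e_2)^2 & & & &1\\ \hline
\dim\IH^k(X_g)\text{ for }g>k & 1&2&4&9
\end{array}
\]
In these degrees, $\IH^k(X_g)$ is dual to the group $H^{2N-k}(X_g)$ computed in \cite{GHT}, since both are determined by the rationally smooth open subset $X_g^{(9)}$.

\begin{thebibliography}{99}

\bibitem{AMRT} A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd edition, Cambridge University Press, 2010.

\bibitem{Bacher} R. Bacher, \emph{On the number of perfect lattices}, J. Th\'eor. Nombres Bordeaux 30 (2018).

\bibitem{Borel1} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974).

\bibitem{Borel2} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981.

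\bibitem{CharneyLee} R. Charney, R. Lee, \emph{Cohomology of the Satake compactification}, Topology 22 (1983).

\bibitem{Coxeter} H. S. M. Coxeter, \emph{Extreme forms}, Canad. J. Math. 3 (1951).

\bibitem{DenefLoeser} J. Denef, F. Loeser, \emph{Weights of exponential sums, intersection cohomology, and Newton polyhedra}, Invent. Math. 106 (1991).

\bibitem{DHS} M. Dutour Sikiri\'c, K. Hulek, A. Sch\"urmann, \emph{Smoothness and singularities of the perfect form compactification of $\mathcal A_g$}, Algebr. Geom. 2 (2015).

\bibitem{FaltingsChai} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Fieseler} K.-H. Fieseler, \emph{Rational intersection cohomology of projective toric varieties}, J. Reine Angew. Math. 413 (1991).

\bibitem{GM} M. Goresky, R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983).

\bibitem{Grushevsky} S. Grushevsky, \emph{Geometry of $\mathcal A_g$ and its compactifications}, in: Algebraic geometry, Seattle 2005, Proc. Sympos. Pure Math. 80, Amer. Math. Soc., 2009.

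\bibitem{GHT} S. Grushevsky, K. Hulek, O. Tommasi, \emph{Stable cohomology of the perfect cone toroidal compactification of $\mathcal A_g$}, J. Reine Angew. Math. 741 (2018).

\bibitem{HulekTommasi} K. Hulek, O. Tommasi, \emph{The topology of $\mathcal A_g$ and its compactifications}, in: Geometry of moduli, Abel Symp. 14, Springer, 2018.

\bibitem{Martinet} J. Martinet, \emph{Perfect lattices in Euclidean spaces}, Springer, 2003.

\bibitem{NamikawaSteenbrink} Y. Namikawa, J. Steenbrink, \emph{Global smoothing of Calabi--Yau threefolds}, Invent. Math. 122 (1995).

\bibitem{Nomizu} K. Nomizu, \emph{On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. 59 (1954).

\bibitem{Reid} M. Reid, \emph{Decomposition of toric morphisms}, in: Arithmetic and geometry II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem{Rogers} C. A. Rogers, \emph{Existence theorems in the geometry of numbers}, Ann. of Math. 48 (1947).

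\bibitem{ShepherdBarron} N. I. Shepherd-Barron, \emph{Perfect forms and the moduli space of abelian varieties}, Invent. Math. 163 (2006).

\bibitem{Stanley} R. Stanley, \emph{Generalized $h$-vectors, intersection cohomology of toric varieties, and related results}, in: Commutative algebra and combinatorics, Adv. Stud. Pure Math. 11, 1987.

\bibitem{Tshishiku} B. Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory 29 (2019).

\bibitem{vanWoerden} W. van Woerden, \emph{An upper bound on the number of perfect quadratic forms}, Adv. Math. 365 (2020).

\bibitem{Weyl} H. Weyl, \emph{The classical groups}, Princeton University Press, 1939.

\end{thebibliography}

\end{document}
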